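# A Polynomial Krohn–Rhodes Theorem and the Cost of Translating Automata into Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Krohn–Rhodes theorem simulates every finite automaton by a cascade of flip-flops and of simple groups that divide its transition monoid. The known bounds on the number of components are exponential. We prove that polynomially many suffice, even for non-deterministic automata. The proof is an induction on the regular $\mathcal D$-length, the parameter introduced by Jecker to bound the Ramsey function of a monoid.

We then determine the cost of translating automata into linear temporal logic, up to the degree of the polynomial in the exponent. If an $n$-state automaton, on finite or infinite words, recognises a first-order definable language, then this language has a formula of size $2^{n^{O(1)}}$. The previous bounds were doubly exponential on finite words and triply exponential on infinite words. Conversely, size $2^{\Omega(n^{1/6})}$ can be necessary, already for counter-free deterministic automata. On finite words, we also compute an equivalent first-order sentence in polynomial time.

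## 1 Introduction

Two results from 1965 describe automata through the groups inside their monoids. Krohn and Rhodes [12] showed that every automaton can be assembled from one-bit memories and simple groups that divide its transition monoid. Schützenberger [21] showed that a regular language is star-free exactly when its syntactic monoid has no non-trivial subgroup. The star-free languages are also those definable in first-order logic (FO) [16] and in linear temporal logic (LTL) [10]. The known proofs produce very large objects, which raises the following question:

> *Given an automaton with $n$ states, how many components are needed to simulate it, and how large is the smallest formula that defines its language?*

The usual proofs are inductions on the size of a monoid, or along a chain of ideals or of sets of states. Such chains can be exponentially long [6]. Jecker [9] met the same obstacle when searching words for consecutive idempotent factors. He showed that this search is governed by the chains of *regular* $\mathcal D$-classes, and that for $n\times n$ Boolean matrices these chains have only quadratic length. We show that the same parameter bounds the length of Krohn–Rhodes decompositions. After three examples, we present our results on cascades, and then their consequences in logic.

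### 1.1 Examples

A cascade is a sequence of automata that read the same word. Each one also sees the states of those that precede it.

**Register.** At each step a register is either left unchanged or overwritten. The choice, and the value written, do not depend on its own content. A register with two states is a *flip-flop*.

**Group.** A group component holds an element of a group. At each step this element is multiplied on the right by a value that does not depend on it. Flip-flops and simple group components are called *primes*.

**Threshold counter.** Counting the letters of $a^k$ up to $n-1$ takes $n$ states. It can be done with $n-1$ flip-flops, the $i$-th of which records whether $k\ge i$. No shorter cascade of registers works, since on input $a^k$ the $i$-th register is constant from step $i$ on. Polynomial length is therefore the best one can hope for.

### 1.2 Cascades

**Related work.** Every deterministic automaton with $n$ states is simulated by a cascade of fewer than $n$ permutation-reset automata [8]. However, the groups in this cascade need not divide the transition monoid, so they can appear even for a counter-free automaton. The holonomy decomposition [5] avoids this, but it may have exponentially many levels. For counter-free automata, the bound that follows from Maler and Pnueli [14] is $2^n$ registers (see [2]). Their exponential lower bound concerns the number of configurations of a cascade, not its length.

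The regular $\mathcal D$-length has recently been used to bound downward closures [15]. Closest to our work, Gimbert, Mascle and Totzke [7] use it to give each word a shallow factorisation, called a summary. A summary may be chosen with knowledge of the whole word. A cascade has to choose its factors online, and without counting modulo $2$ unless the monoid permits it.

**Our contributions.** Our bound involves four parameters of a finite monoid $M$:

- the *regular $\mathcal D$-length* $L$, the largest size of a chain of regular $\mathcal D$-classes;
- the number of bits $b=\lceil\log_2(|M|+1)\rceil$;
- the *index* $r$, the least positive integer such that $m^r$ lies in a subgroup for every $m\in M$;
- the number $\gamma$ of simple groups that divide $M$, up to isomorphism.

**Theorem 1.** *Every morphism $\alpha:A^*\to M$ is computed by a cascade of $O(Lb(b^2+b\gamma+r))$ primes, whose groups all divide $M$. If $M$ is aperiodic, $\alpha$ is computed by a cascade of $O(Lb(b+r))$ registers of $O(b)$ bits each.*

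The transition monoid of an $n$-state automaton embeds in the monoid $T_n$ of partial transformations if the automaton is deterministic, and in the monoid $B_n$ of Boolean matrices in general. The following upper bounds are justified in Appendix A. The first row is taken from [9].

| | $M$ divides $T_n$ | $M$ divides $B_n$ |
|---|---|---|
| $L$ | $n+1$ | $(n^2+n+2)/2$ |
| $b$ | $O(n\log n)$ | $n^2+1$ |
| $r$ | $n$ | $(n-1)^2+1$ |
| $\gamma$ | $O(n\log^2 n)$ | $O(n\log^2 n)$ |

Substituting them in Theorem 1 gives the following.

**Theorem 2.** *The transition morphism of an $n$-state automaton is computed by a cascade of $O(n^8)$ primes, whose groups divide its transition monoid. If the automaton is deterministic, $O(n^4\log^4 n)$ primes suffice.*

The bound on $\gamma$ uses the classification of finite simple groups. Our results on aperiodic monoids and on logic do not.

### 1.3 From automata to logic

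**Related work.** On finite words, Wilke [24] translates counter-free deterministic automata into LTL formulas of doubly exponential size. On infinite words, Boker, Lehtinen and Sickert [2] translate them into formulas of triply exponential size and doubly exponential temporal depth. Their lower bounds for deterministic and non-deterministic automata are linear and quadratic respectively. We know of no earlier superpolynomial lower bound, and of no earlier subexponential translation into FO.

**Our contributions.** We show that the cost of the translation into LTL is $2^{n^{\Theta(1)}}$.

**Theorem 3.** *Let $K$ be an FO-definable language over an alphabet $A$. Suppose that $K$ is recognised by an $n$-state non-deterministic finite automaton, Büchi automaton, or deterministic Muller automaton. Then $K$ is defined by an LTL formula of temporal depth $n^{O(1)}$ and size $|A|\cdot2^{n^{O(1)}}$.*

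**Theorem 4.** *There are counter-free deterministic automata with $n$ states, over four letters, for which every equivalent LTL formula has size $2^{\Omega(n^{1/6})}$.*

Theorem 3 does not require the automaton itself to be counter-free. For instance, an LTL formula with past operators has a Büchi automaton of exponential size [13], so its past operators can be removed at doubly exponential cost. We do not determine the exact exponent between Theorems 3 and 4.

For first-order logic there is no exponential cost at all.

**Theorem 5.** *Given a non-deterministic finite automaton whose language is FO-definable, one can compute in polynomial time an FO sentence that defines this language.*

## 2 Definitions and notations

**Monoids.** We write $m^\#$ for the idempotent power of $m$. A monoid *divides* $M$ if it is a quotient of a subsemigroup of $M$. It is *aperiodic* if its subgroups are trivial.

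Following [9], we write $m\le_{\mathcal D}m'$ if $m=xm'y$ for some $x,y$. The associated equivalence is denoted $\sim$, and its classes are the $\mathcal D$-classes. A class is *regular* if it contains an idempotent. We use the standard theory of Green's relations [20], in particular the following two facts.

- If $a\sim a'\sim aa'$, then the class of $a$ is regular. We then call the pair $(a,a')$ *smooth*.
- (Rees.) The elements of a regular class can be written as triples $(i,g,\lambda)$, with $g$ in a fixed maximal subgroup $G$ of the class. There is a matrix $P$ over $G\cup\{0\}$ such that $(i,g,\lambda)(i',g',\lambda')$ stays in the class exactly when $P_{\lambda i'}\neq0$. In that case the product is $(i,gP_{\lambda i'}g',\lambda')$.

**Cascades.** A *cascade* is a sequence of registers and group components, each with an initial state. The *instruction* that a component receives at a step is a function of the current letter and of the old states of the earlier components. It may thus use their new states as well. A register of $k$ bits amounts to $k$ flip-flops.

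A *configuration* is a tuple of states, one per component. The cascade *computes* $\alpha:A^*\to M$ if the configuration reached on $w$ determines $\alpha(w)$. In that case $\alpha(A^*)$ is a quotient of the transition monoid of the cascade, so it divides the iterated wreath product of the components.

**Logic.** LTL formulas are built from letters with $\neg,\wedge,\vee$, next ($\mathsf X$) and until ($\mathsf U$). The operators $\mathsf F$ and $\mathsf G$ are the usual abbreviations. The *size* of a formula is the number of nodes of its syntax tree, and its *temporal depth* is the nesting depth of $\mathsf X$ and $\mathsf U$. On finite words, we ignore the empty word, and $\mathsf X\varphi$ is false at the last position. FO uses the order on positions and one predicate per letter.

An FO-definable language of finite words has an aperiodic syntactic monoid [16, 21]. A deterministic automaton is *counter-free* if no word permutes cyclically a set of two or more states. Its language is then FO-definable.

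## 3 Short cascades

We fix a monoid $M$, and distinct $b$-bit codes for its elements and for a blank symbol. We first treat products inside a group (Subsection 3.1) and inside a regular $\mathcal D$-class (Subsection 3.2). We then show how to halve the length of an arbitrary product (Subsection 3.3), and combine these tools (Subsection 3.4).

**Stages.** A *stream* supplies, at each step, either nothing or an element of $M$, called an *item*. A *stage* is a cascade that reads a stream and outputs a stream. Its output at a step is a function of its input and its old configuration, and it is idle when no item arrives.

At every moment, the items received by a stage must be split into consecutive *closed blocks*, which never change afterwards, followed by a possibly empty *pending block*. We require that:

- the items output so far are the products of the closed blocks, in order;
- the configuration determines the product of the pending block.

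Feeding one stage into another gives a stage. If their pending products are $p_1$ and $p_2$, the combined pending product is $p_2p_1$.

### 3.1 Group: coset algorithm

We use the classical coordinates of Krasner and Kaloujnine [11]. Since $M$ may have many maximal subgroups, we make them share the same components.

**Lemma 6.** *There is a cascade of $O(b(b+\gamma))$ primes, called an accumulator, whose configuration determines a value $p$ subject to two commands:*

- *start $g$, for $g$ in a subgroup of $M$, sets $p:=g$;*
- *multiply $g$, for $g$ in the same maximal subgroup as $p$, sets $p:=pg$.*

*Proof.* For each maximal subgroup $G$, fix a composition series $G=G_0\rhd G_1\rhd\dots\rhd G_\ell=\{1\}$. Note that $\ell\le b$. A first register stores the argument of the latest start, which determines $G$. It is followed by $b$ levels. Each level has one component for every simple group dividing $M$, followed by one register. Levels beyond $\ell$ stay idle.

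Suppose that the levels before $i$ determine the coset $G_{i-1}p$. Let $\rho(p)$ be a fixed representative of this coset, and let $c(p)$ be the class of $p\rho(p)^{-1}$ in $G_{i-1}/G_i$. Then $\rho(p)$ and $c(p)$ determine $G_ip$.

Let $t$ be the state of the component of level $i$ that is isomorphic to $G_{i-1}/G_i$, and let $z$ be the content of the register of level $i$. We maintain $zt=c(p)$.

- On *start $g$*, we keep $t$ and write $z:=c(g)t^{-1}$.
- On *multiply $g$*, we keep $z$ and multiply $t$ by the class of $\rho(p)g\rho(pg)^{-1}$. This element lies in $G_{i-1}$, and it is known from the earlier levels.

Hence level $i$ determines $G_ip$, and level $\ell$ determines $p$. ∎

When $M$ is aperiodic, the accumulators below are not needed and we omit them.

### 3.2 Regular $\mathcal D$-class: smoothing algorithm

**Lemma 7.** *There is a stage, made of two registers and an accumulator, in which any two consecutive outputs $x,x'$ satisfy $xx'<_{\mathcal D}x$ or $xx'<_{\mathcal D}x'$.*

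**Algorithm.** The first register holds the latest item $a$. The second holds the first item of the pending block. When an item $a'$ arrives:

1. If $(a,a')$ is smooth, add $a'$ to the pending block. Writing $a=(i,g,\lambda)$ and $a'=(i',g',\lambda')$, multiply the accumulator by $P_{\lambda i'}g'$.
2. Otherwise, close the pending block, if there is one, and open a new block with $a'$. If the class of $a'$ is regular, start the accumulator with the group coordinate of $a'$.

**Proof of correctness.** A block in a non-regular class has a single item. In a regular class, the three Rees coordinates of the pending product are given by the first item, the accumulator and the latest item. In both cases the configuration determines the product, and this product is in the class of the items.

Let $x,x'$ be the products of two consecutive closed blocks. Let $a$ be the last item of the first block, and $a'$ the first item of the second. If $x\sim xx'\sim x'$, then $a\sim a'$ and
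$$a\sim xx'\le_{\mathcal D}aa'\le_{\mathcal D}a .$$
So $(a,a')$ is smooth, and the first block would not have been closed there. ∎

### 3.3 Arbitrary items: halving algorithm

Grouping items two by two would require counting modulo $2$. Instead, we break the symmetry using the items themselves. We merge runs of equal items, and then apply one round of the deterministic coin tossing of Cole and Vishkin [3]. This combination is known from data structures for strings [17].

**Lemma 8.** *There is a stage, made of an accumulator, $r$ flip-flops and $O(b)$ registers of $O(b)$ bits, in which every closed block has at least two items.*

It is the composition of the two following stages.

**Run stage.** The blocks are the maximal runs of equal items. A register holds the latest item $a$. If the pending block is $a$ repeated $k$ times, the $i$-th flip-flop records whether $k\ge i$, for $1\le i\le r$. When an item arrives, the first flip-flop is set to $1$. For $i>1$, the $i$-th receives the old value of the $(i-1)$-th if the item equals $a$, and $0$ otherwise.

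The accumulator computes $(a^\#a)^k$, which equals $a^k$ when $k\ge r$. So the configuration determines $a^k$ for every $k$. Each output $a^k$ is given the code of $a$ as its *colour*. Consecutive outputs have distinct colours.

**Colour stage.** Let $c_1,c_2,\dots$ be the colours received. For $t\ge2$, let $i\in[0,b-1]$ be the first position at which $c_{t-1}$ and $c_t$ differ, and set
$$d_t=2i+(\text{bit } i \text{ of } c_t)\in[0,2b-1].$$
Item $t$ opens a new block if $t=1$, or if $t\ge4$ and $d_{t-2}<d_{t-1}>d_t$.

A shift register of length three stores the latest colours, which suffices to apply this rule. A second shift register, of length $4b$, stores the latest items, each with a flag telling whether it opened a block.

**Proof of correctness.** We have $d_t\ne d_{t+1}$: if both use the same position $i$, then $c_t$ and $c_{t+1}$ differ at $i$. Two consecutive items cannot both open a block, so every closed block has at least two items.

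A sequence in $[0,2b-1]$ with distinct neighbours and no interior peak first decreases and then increases. It thus has at most $4b-1$ terms. It follows that every block has at most $4b$ items, so the second shift register determines the pending product. ∎

### 3.4 General setting

The *depth* of $m\in M$ is the largest size of a chain of regular $\mathcal D$-classes that all lie above or at $m$. It is between $1$ and $L$, and it cannot decrease when we go down in the $\mathcal D$-order. If $e$ is idempotent and $e<_{\mathcal D}m$, then $e$ has larger depth than $m$.

A *phase* consists of one smoothing stage followed by $b+1$ halving stages.

**Lemma 9.** *If all the inputs of a phase have depth at least $d$, then all its outputs have depth at least $d+1$.*

*Proof.* An output $m$ is a product $x_1\cdots x_N$ of $N\ge2^{b+1}\ge2|M|$ consecutive outputs of the smoothing stage. Each $x_i$ has depth at least $d$.

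Two of the $|M|+1$ prefixes of lengths $0,2,\dots,2|M|$ have the same product. So there is a prefix product $p$ with $p=py$, where $y$ is the product of the next two or more items. Let $x_i,x_{i+1}$ be the first two of them. Then $p=py^\#$, and hence
$$m\le_{\mathcal D}y^\#\le_{\mathcal D}x_ix_{i+1}.$$
By Lemma 7, the idempotent $y^\#$ is strictly below $x_i$ or strictly below $x_{i+1}$. Its depth is thus at least $d+1$, and so is the depth of $m$. ∎

**Proof of Theorem 1.** We compose $L$ phases, and feed them the item $\alpha(a)$ for each letter $a$. By Lemma 9, an output of the last phase would have depth greater than $L$, so there is none. The pending product is therefore $\alpha(w)$.

There are $O(Lb)$ smoothing and halving stages. Each has $O(b^2+b\gamma+r)$ primes. In the aperiodic case, each has $O(b+r)$ registers. ∎

The construction remains correct if $L$, $b$ and $r$ are replaced with upper bounds.

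## 4 Size of temporal formulas

We prove Theorem 3 by describing a cascade that reads the word backwards (Subsection 4.1). We prove Theorem 4 by showing that a small formula forgets most single changes to its input (Subsection 4.2).

### 4.1 Upper bound

**Finite words.** Let $\alpha:A^*\to M$ be the syntactic morphism of $K$. The monoid $M$ is aperiodic and divides $B_n$. Apply Theorem 1 to the opposite monoid, which has the same parameters. We get a cascade of $h=O(n^6)$ registers, with $f=O(n^8)$ bits in total. It reads the word from right to left, and its instructions depend on a letter only through its image under $\alpha$.

We define by induction a formula $\varphi_{i,z}$ that holds at position $t$ if register $i$ contains $z$ after position $t$ is read. The instruction of register $i$ at $t$ depends on the image of the letter at $t$, and on the contents of the earlier registers at $t+1$. The statement "register $j$ contains $z$ at $t+1$" is expressed by $\neg\mathsf X\neg\varphi_{j,z}$ if $z$ is the initial value, and by $\mathsf X\varphi_{j,z}$ otherwise.

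Listing all cases gives formulas $\mathit{keep}_i$ and $\mathit{write}_{i,z}$ that describe the instruction. We set
$$\varphi_{i,z}=\mathit{keep}_i\ \mathsf U\ \mathit{write}_{i,z},$$
and add the disjunct $\mathsf G\,\mathit{keep}_i$ if $z$ is the initial value.

Each register adds $2$ to the temporal depth and multiplies the size by $2^{O(f)}$. A final disjunction over configurations defines $\alpha^{-1}(m)$ for any $m\in M$, and hence defines $K$. The depth is $O(h)$ and the size is $|A|\cdot2^{O(hf)}$.

**Infinite words.** Let $M$ be Arnold's syntactic semigroup of $K$, with a new identity adjoined, and let $\alpha$ be the associated morphism. We use three facts.

- The monoid $M$ is aperiodic [4, 19].
- If the words $u_i$ are non-empty, whether $u_1u_2\cdots\in K$ depends only on the sequence $\alpha(u_1),\alpha(u_2),\dots$ [1].
- The monoid $M$ divides $B_{n'}$ for some $n'=O(n^2)$ (Appendix A).

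We build the same backward cascade and evaluate the formulas $\varphi_{i,z}$ on an infinite word $w$. Each register then holds the value of its nearest write to the right, or its initial value if there is none.

Number the smoothing, run and colour stages in order, and consider one that receives infinitely many items. Its cuts between blocks follow the same rules as before, because these rules only involve registers that are written at every item. If it makes infinitely many cuts, then all its blocks are finite, and its outputs and pending products are correct.

By Lemma 9, this cannot happen for all stages. So exactly one stage $j$ receives infinitely many items and outputs finitely many. It is a smoothing stage or a run stage, since the blocks of a colour stage are bounded.

Let $\mathit{in}_j$ and $\mathit{out}_j$ be formulas stating that stage $j$ receives, or outputs, an item at the current position. Set
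$$\theta_j=\mathsf G\mathsf F\,\mathit{in}_j\wedge\mathsf G\neg\mathit{out}_j,\qquad\theta=\textstyle\bigvee_j\theta_j .$$
The formula $\theta$ holds exactly from some position $t$ on.

**Claim.** *Whether $w\in K$ is determined by $j$, the configuration at $t$, and the image of the prefix before $t$.*

*Proof.* The suffix starting at $t$ factorises as $uv_1v_2\cdots$. Here $\alpha(u)$ is the pending product of the stages before $j$, and the $x_k=\alpha(v_k)$ are the items that stage $j$ receives at positions from $t$ on. The configuration at $t$ determines $\alpha(u)$ and $x_1$.

If $j$ is a run stage, all the $x_k$ equal $x_1$, and we are done. Otherwise, all products $x_k\cdots x_l$ lie in one regular class. Fix an idempotent $e$ that is $\mathcal R$-equivalent to $x_1$.

By Ramsey's theorem, the $v_k$ can be grouped into factors with images $y,e',e',\dots$, where $e'$ is idempotent and $ye'=y$. Then $e\mathrel{\mathcal R}y\mathrel{\mathcal L}e'$. So the class contains an element $y'$ with $yy'=e$ and $y'y=e'$. The sequence $y,y',y,y',\dots$ can be grouped both as $y,e',e',\dots$ and as $e,e,\dots$. Hence we can replace $v_1v_2\cdots$ with a sequence of factors of image $e$ without changing membership in $K$. ∎

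The stage $j$ and the configuration $c$ at $t$ are tested by $\neg\theta\ \mathsf U\ (\theta_j\wedge\varphi_c)$, where $\varphi_c$ is the conjunction of the formulas $\varphi_{i,z}$ describing $c$.

The prefix is empty if $\theta$ holds at the first position. Otherwise, its image is tested by the formula for finite words, relativised to the positions where $\theta$ fails. To relativise, replace $\mathsf X\psi$ with $\mathsf X(\neg\theta\wedge\psi)$, and $\psi\,\mathsf U\,\chi$ with $\psi\,\mathsf U\,(\neg\theta\wedge\chi)$.

A disjunction over the accepting cases defines $K$. It has polynomial depth and size $2^{n^{O(1)}}$, counting each test of the image of a letter as one node. Expanding these tests multiplies the size by $O(|A|)$. This proves Theorem 3. ∎

### 4.2 Lower bound

**Networks.** A *network* consists of a forest whose nodes hold one bit each, an initial state, and a sequence of steps divided into $D$ consecutive *cells*. Its input is a vector $x\in\{0,1\}^D$.

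At a step of cell $j$, the new bit of a node is a monotone function of its own old bit, and of the old and new bits of its children. This function may depend in any way on the node, the step and $x_j$.

Let $x^j$ denote $x$ with its $j$-th bit flipped. For uniformly random $x$ and $j$, consider the probability that $x$ and $x^j$ lead to different final states. Let $P(s,D)$ be its supremum over all networks with $D$ cells and at most $s$ nodes. Thus $P(0,D)=0$.

A *point* is a pair of a node and a time. A *path* is a sequence of points, each of which is an argument in the update of the next one. Every node counts as one of its own descendants.

**Key lemma.** The proof has two ingredients. The first is the classical bound on the total influence of a monotone function. The second is that paths with different values cannot cross. The underlying planarity of LTL evaluation was used by Kuhtz and Finkbeiner [25] to design parallel algorithms.

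**Lemma 10.** *For all $s,R,D\ge1$,*
$$P(s,R^3D)\le\frac{2s^2}{R}+2s\,P(\lfloor s/2\rfloor,D).$$

*Proof.* Divide the cells into $R^2$ *periods*, each made of $R$ *windows* of $D$ cells. If $x$ and $x^j$ lead to different final states, they also lead to different states at the end of the period containing $j$. We distinguish whether these two states are comparable in the componentwise order.

**Comparable states.** Fix an offset within a period, and let $j_i$ be the cell of period $i$ that has this offset. Let $\xi_i(x)$ be $1$ if the state at the end of period $i$ is strictly larger on $x$ than on $x^{j_i}$. Let it be $-1$ if this state is strictly smaller, and $0$ otherwise.

Flipping bit $j_i$ negates $\xi_i$, and preserves $\xi_k$ for every $k<i$. So the $\xi_i$ have mean zero and are pairwise orthogonal.

Let $\Phi(x)\in[0,s]$ be the number of ones in the final state. By monotonicity, $\xi_i(x)\bigl(\Phi(x)-\Phi(x^{j_i})\bigr)$ is non-negative. It is at least $1$ when $\xi_i(x)\ne0$ and the final states differ. Its mean is $2\,\mathbb E[\xi_i\Phi]$. By the Cauchy–Schwarz inequality,
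$$\sum_i2\,\mathbb E[\xi_i\Phi]=2\,\mathbb E\Bigl[\bigl(\Phi-\tfrac s2\bigr)\sum_i\xi_i\Bigr]\le sR .$$
Averaging over the $R^2$ periods and over the offsets, this case has probability at most $s/R$.

**Incomparable states.** Fix $x$ and a period, ending at time $T$. For a node $\nu$ and a time $\tau$ of this period, let $C_\nu(\tau)$ be the set of nodes $\mu$ such that some path from $(\mu,\tau)$ to $(\nu,T)$ has a constant value on input $x$. Let $\widehat C_\nu(\tau)$ be the set of their descendants.

Paths never go down in the forest, so $\widehat C_\nu(\tau)$ can only grow with $\tau$. Call a window *calm* if none of the sets $\widehat C_\nu$ changes during it. At most $s^2$ windows of the period are not calm. So $j$ lies in such a window with probability at most $s^2/R$.

Now suppose that $j$ lies in a calm window, running from time $\tau_1$ to time $\tau_2$, and that the states at time $T$ are incomparable. Then there are $c\in\{0,1\}$ and two nodes $\nu,\nu'$ whose values at time $T$, on the inputs $(x,x^j)$, are $(c,1-c)$ and $(1-c,c)$ respectively. We name them so that $\nu'$ is not a descendant of $\nu$.

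After time $\tau_2$, both inputs use the same monotone functions. Hence a point with a given pair of distinct values has an argument with the same pair of values. Tracing back, we obtain:

- a path from some $(\mu,\tau_2)$ to $(\nu,T)$, with values $(c,1-c)$ throughout;
- a path $\pi'$ from some $(\mu',\tau_2)$ to $(\nu',T)$, with values $(1-c,c)$ throughout.

Let $a$ be the topmost ancestor of $\mu$ in $\widehat C_\nu(\tau_2)$. Since the window is calm, $a\in C_\nu(\tau)$ for every $\tau\in[\tau_1,\tau_2]$. So on input $x$ the node $a$ has value $c$ during the whole window. Moreover, some path $\pi$ of value $c$ leads from $(a,\tau_2)$ to $(\nu,T)$.

We claim that $\mu'$ is not a descendant of $a$. Otherwise $\pi$ and $\pi'$ both run along the chain of ancestors of $\mu'$. At each time they occupy intervals of this chain, which are disjoint because the two paths have different values on $x$. At time $\tau_2$, the interval of $\pi'$ is the lower one. When a path passes to the next time, it goes up by at most one node and never goes down. So the interval of $\pi'$ remains the lower one until time $T$. This makes $\nu'$ a descendant of $\nu$, a contradiction.

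Consider two networks on the $D$ cells of the window, both started from the true state at time $\tau_1$.

- The first is the subtree rooted at $a$. Its final states on $x$ and $x^j$ differ at $\mu$.
- The second consists of all the other nodes, with the bit of $a$ replaced by the constant $c$. On $x$ it follows the true run, so $\mu'$ ends with value $1-c$. On $x^j$ the true value of $\mu'$ is $c$, and by monotonicity replacing $a$ with $c$ preserves this value. So its final states differ as well.

One of these two networks has at most $\lfloor s/2\rfloor$ nodes, and which one depends only on $a$. There are at most $2s$ choices of $(a,c)$. Once the window and the earlier input bits are fixed, each choice gives a fixed network. By a union bound, the calm case has probability at most $2s\,P(\lfloor s/2\rfloor,D)$.

Adding the three contributions proves the lemma. ∎

**Lemma 11.** *If $1\le s<2^k$ and $D=2^{3k(k+1)(k+2)}$, then $P(s,D)<1$.*

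*Proof.* Let $R=2^{(k+1)(k+2)}$, so that $D=R^{3k}$. After $k$ halvings no node is left. So $k$ applications of Lemma 10 give
$$P(s,D)\le\frac{2s^2}{R}\sum_{i<k}(2s)^i\le\frac{2s^2(2s)^k}{R}<\frac{2^{k^2+3k+1}}{R}=\frac12 .\qquad∎$$

**Witness.** Let $q$ be a prime. We build a counter-free automaton that counts modulo $q$ for exponentially many steps. The alphabet is $\{\mathsf{stay},\mathsf{move},0,1\}$. A *round* is a letter $\mathsf{stay}$ or $\mathsf{move}$, followed by a number $c$ written with $q$ bits, least significant bit first.

Between rounds, the automaton is in a *boundary state* $(i,\beta)$, with $i\in\mathbb Z_q$ and $\beta\in\{0,1\}$. It processes a round as follows.

1. If bit $i$ of $c$ is not $\beta$, or if $c=2^q-1$, it enters a rejecting sink.
2. Otherwise, it sets $i'=i$ for $\mathsf{stay}$ and $i'=i+1$ for $\mathsf{move}$, and goes to $(i',\beta')$, where $\beta'$ is bit $i'$ of $c+1$.

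Badly formatted input also leads to the sink. Inside a round, it is enough to store $i$, the number of bits read, and a constant number of further bits. So there are $O(q^2)$ states. The initial state is $(0,0)$, and the final states are $(0,0)$ and $(0,1)$.

Consider a word whose rounds carry the numbers $0,1,\dots,N-1$, with $N\le2^q-1$. It is accepted exactly when its number of $\mathsf{move}$ letters is divisible by $q$.

**Lemma 12.** *This automaton is counter-free.*

*Proof.* Suppose that a word $w$ permutes cyclically a set $C$ of at least two states. The sink is not in $C$, so $w$ contains a letter $\mathsf{stay}$ or $\mathsf{move}$. Replacing $w$ with a conjugate, we may assume that $C$ consists of boundary states and that $w$ is a sequence of rounds.

After reading $w$, the bit $\beta$ is determined by $i$. So the states of $C$ have distinct first coordinates. The word $w$ adds a constant to this coordinate, and the constant is not zero. As $q$ is prime, all $q$ coordinates occur in $C$.

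Hence, at every boundary in $ww$, the runs from $C$ together check all the bits of the next number. Each number in $ww$ is therefore the successor of the previous one. This is impossible, since the first number of $w$ appears twice. ∎

**Proof of Theorem 4.** Let $\varphi$ define the language of this automaton. Let $s$ be its size, let $k=\lfloor\log_2s\rfloor+1$, and let $D=2^{3k(k+1)(k+2)}$. Suppose that $D+q\le2^q-1$.

Consider the words of $D+q$ rounds that carry the numbers $0,1,\dots,D+q-1$. Fix the last round. The $D$ rounds before it, read from right to left, will be the cells. The bit $x_j$ chooses between $\mathsf{stay}$ and $\mathsf{move}$ in cell $j$.

Give each node of the syntax tree of $\varphi$ the truth value of its subformula at the current position. Complement this bit if the node lies under an odd number of negations. Since
$$\psi\,\mathsf U\,\chi\equiv\chi\vee\bigl(\psi\wedge\mathsf X(\psi\,\mathsf U\,\chi)\bigr),$$
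these bits form a network with $s$ nodes. Its initial state is given by the fixed last round.

For any $x$ and $j$, the numbers of moves in $x$ and $x^j$ differ by one. We can fill the first $q-1$ rounds so that exactly one of the two words is accepted. So the two final states of the network differ. This gives $P(s,D)=1$, contradicting Lemma 11.

Therefore $D+q>2^q-1$, which gives $k=\Omega(q^{1/3})$. Choosing $q=\Theta(\sqrt n)$ by Bertrand's postulate, we obtain $s=2^{\Omega(n^{1/6})}$. ∎

The same proof applies to infinite words, after appending an infinite repetition of a new letter.

## 5 First-order sentences

We prove Theorem 5. Let $\mathcal A$ be an automaton with $n$ states, and let $M$ be the syntactic monoid of its language. We encode an element of $M$ by the lexicographically least transition matrix of a word in its class. We build the cascade of Theorem 1 with the upper bounds for $B_n$, and view it as $f=O(n^8)$ flip-flops.

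**Computing the instructions.** Whether a matrix is the transition matrix of some word can be decided in polynomial space, by guessing the word letter by letter and applying Savitch's theorem. By enumerating matrices, we can then compute syntactic equivalence, codes, products and Green's relations in polynomial space.

Since $M$ is aperiodic, the product of a block of a smoothing stage is the unique element that is $\mathcal R$-equivalent to its first item and $\mathcal L$-equivalent to its last. The other stages only use products and comparisons of codes. On configurations that are not reachable, any default answer will do.

So the instruction of each flip-flop is computable in polynomial space from $\mathcal A$, the letter and the earlier bits. So is the test that a configuration is accepting. By the construction of Stockmeyer and Meyer [23], we obtain in polynomial time quantified Boolean formulas for these functions, with the bits as free variables.

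**Building the sentence.** Words of length at most one are treated separately. On longer words, we simulate Boolean variables by position variables that range over two fixed positions.

We define a formula $\psi_i(x,\bar c)$ stating that the first $i$ flip-flops hold $\bar c$ just before position $x$ is read. Let $\psi_0$ be true, and let
$$\psi_{i+1}(x,\bar c,d)=\exists y\le x\ \forall z\ \exists\bar c'\ \bigl(\psi_i(z,\bar c')\wedge\chi_i\bigr).$$
Here $y$ is the position of the last write before $x$, and $y=x$ means that there is none. Let $I$ be the instruction of flip-flop $i+1$, computed from $\bar c'$ and the letter at $z$. The formula $\chi_i$ is the conjunction of the following conditions:

- if $z=x$, then $\bar c'=\bar c$;
- if $z=y<x$, then $I$ writes $d$;
- if $y<z<x$, or if $z<x=y$, then $I$ keeps the state;
- if $y=x$, then $d$ is the initial state.

The formula $\psi_i$ occurs only once in $\psi_{i+1}$, so $\psi_f$ has polynomial size. The final sentence uses $\psi_f$ to obtain the configuration before the last position, and states that the last letter leads to acceptance. ∎

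**Shared subformulas.** Theorem 4 counts the nodes of the syntax tree. Suppose that $\mathrm{PSPACE}\subseteq\mathrm{P/poly}$. Then the instructions above have circuits of polynomial size. Applied to flip-flops, the construction of Subsection 4.1 for finite words then needs only polynomially many distinct subformulas. So a superpolynomial lower bound on the number of distinct subformulas would imply $\mathrm{PSPACE}\not\subseteq\mathrm{P/poly}$.

## References

1. A. Arnold. A syntactic congruence for rational ω-languages. *Theoret. Comput. Sci.* 39, 1985.
2. U. Boker, K. Lehtinen, S. Sickert. On the translation of automata to linear temporal logic. FoSSaCS 2022.
3. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Inform. and Control* 70, 1986.
4. V. Diekert, P. Gastin. First-order definable languages. In *Logic and Automata: History and Perspectives*, 2008.
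5. S. Eilenberg. *Automata, Languages, and Machines*, Vol. B. Academic Press, 1976.
6. L. Fleischer, M. Kufleitner. Green's relations in finite transformation semigroups. CSR 2017.
7. H. Gimbert, C. Mascle, P. Totzke. Optimal sequential flows. arXiv:2511.13806.
8. A. Ginzburg. *Algebraic Theory of Automata*. Academic Press, 1968.
9. I. Jecker. A Ramsey theorem for finite monoids. STACS 2021; arXiv:2101.05895.
10. H. Kamp. *Tense Logic and the Theory of Linear Order*. PhD thesis, UCLA, 1968.
11. M. Krasner, L. Kaloujnine. Produit complet des groupes de permutations et problème d'extension de groupes. *Acta Sci. Math. (Szeged)* 13–14, 1950–1951.
12. K. Krohn, J. Rhodes. Algebraic theory of machines I. *Trans. Amer. Math. Soc.* 116, 1965.
13. O. Lichtenstein, A. Pnueli, L. Zuck. The glory of the past. Logics of Programs, 1985.
14. O. Maler, A. Pnueli. Tight bounds on the complexity of cascaded decomposition of automata. FOCS 1990.
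15. R. Mandel, C. Mascle, G. Zetzsche. The complexity of downward closures of indexed languages. arXiv:2601.19466.
16. R. McNaughton, S. Papert. *Counter-Free Automata*. MIT Press, 1971.
17. K. Mehlhorn, R. Sundar, C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. *Algorithmica* 17, 1997.
18. J. S. Montague, R. J. Plemmons. Maximal subgroups of the semigroup of relations. *J. Algebra* 13, 1969.
19. D. Perrin, J.-É. Pin. *Infinite Words*. Elsevier, 2004.
20. J.-É. Pin. *Mathematical Foundations of Automata Theory*. Lecture notes.
21. M.-P. Schützenberger. On finite monoids having only trivial subgroups. *Inform. and Control* 8, 1965.
22. Š. Schwarz. On a sharp estimation in the theory of binary relations on a finite set. *Czechoslovak Math. J.* 20, 1970.
23. L. Stockmeyer, A. Meyer. Word problems requiring exponential time. STOC 1973.
24. Th. Wilke. Classifying discrete temporal properties. STACS 1999.
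25. L. Kuhtz, B. Finkbeiner. LTL path checking is efficiently parallelizable. ICALP 2009.

## A Parameters of transition monoids

**Division.** The parameters $b$, $r$ and $\gamma$ clearly cannot increase when we pass to a divisor. For $L$ we use its other description [9, Appendix B]. It is the largest size of a sequence of distinct idempotents $e_1,e_2,\dots$ with $e_ie_{i+1}=e_{i+1}=e_{i+1}e_i$.

Such a sequence in a subsemigroup is also one in the whole monoid. Given such a sequence in a quotient, choose preimages $x_i$ of the $e_i$, and set $f_1=x_1^\#$ and $f_{i+1}=(f_ix_{i+1}f_i)^\#$. Then $f_i$ is an idempotent preimage of $e_i$, and $f_if_{i+1}=f_{i+1}=f_{i+1}f_i$. So the sequence lifts.

**Length and index.** The values of $L$ for $T_n$ and $B_n$ are given in [9, Section 1.3 and Theorem 2]. The images of the powers of a partial transformation stabilise within $n$ steps, so $r\le n$ for $T_n$. The powers of an $n\times n$ Boolean matrix are periodic from exponent $(n-1)^2+1$ on [22].

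**Simple groups.** Every subgroup of $B_n$ embeds in the symmetric group on $n$ points [18], and $T_n$ embeds in $B_n$. So the order of a simple group that divides either monoid is a divisor of $n!$.

There are $O(n)$ cyclic, alternating and sporadic groups with this property. By the classification, the remaining simple groups fall into finitely many families of Lie type, indexed by a rank $\rho$ and a prime power $p^e$. The order of such a group is divisible by $p^{e\rho}$. The exponent of $p$ in $n!$ is at most $n/(p-1)$, so $(p-1)e\rho\le n$. There are $O(n\log^2n)$ triples of positive integers with product at most $n$, which gives the bound on $\gamma$.

**Automata on infinite words.** Let $Q$ be the set of states. For $F\subseteq Q$, extend the states with a flag that is raised when a state of $F$ is entered. The transition matrices of the extended automaton define a morphism into $B_{2n}$.

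For a Büchi automaton, take $F$ to be the set of accepting states. For a deterministic Muller automaton, take the block-diagonal sum over all singletons $F$. In both cases, whether $u_1u_2\cdots$ is accepted depends only on the matrices of the non-empty factors $u_i$. So Arnold's semigroup is a quotient of the semigroup of these matrices [1]. One more diagonal entry, equal to $1$ only for the empty word, accounts for the new identity. Hence the monoid of Subsection 4.1 divides $B_{2n^2+1}$.
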